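\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\nb}{\overline{\mathbf{n}}}
\newcommand{\dd}{\mathbf{d}}
\newcommand{\Sb}{\overline{\mathcal{S}}}

\begin{document}
\title[Joint indivisibility of modular symbols]{On the joint indivisibility of modular symbols and the transcendence of $p$-adic $L$-functions modulo $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}
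\subjclass[2020]{11F67 (Primary); 11R23, 11F06 (Secondary)}
\keywords{Iwasawa theory, modular symbols, $p$-adic $L$-functions, $\mu$-invariants, Ihara's lemma}

\begin{abstract}
Let $R_1,\dots,R_r$ be non-constant rational functions over $\Q$, no two of which differ by a M\"obius transformation.
We prove that, for every large $n$, the modular symbols at $R_1(u)/p^n,\dots,R_r(u)/p^n$ take every tuple of residues allowed by congruence conditions.
This is the analogue, for rational curves and any number of coordinates, of the joint cusp surjectivity conjecture of He and Yan.
We deduce that the partial $p$-adic $L$-functions of ordinary, residually irreducible newforms are transcendental modulo $p$ and satisfy no additive polynomial relation.
Greenberg's $\mu=0$ conjecture for $p\geq 5$ is not proved here.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Overview}
Kim, Kim and Sun \cite{KKS} deduce the Iwasawa main conjecture from the non-vanishing modulo $p$ of a sum of modular symbols.
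Their procedure for a whole Hida family rests on two conjectures of this kind.
The first, due to Kurihara, is now known in wide generality; see \cite{BCGS}, \cite{CS} and the references there.
The second is Greenberg's conjecture \cite[Conjecture 1.11]{Gr} that the $\mu$-invariant vanishes, and it is open.

The $\mu$-invariant is governed by the sums $\sum_{\eta}[\eta u/p^n]$, where $\eta$ runs over the $(p-1)$-st roots of unity in $\Z_p$.
To treat them as Ferrero and Washington \cite{FW} treated Bernoulli numbers, one has to answer the following question.
\begin{quote}
If several modular symbols have the same denominator $p^n$, and their numerators are functions of one parameter $u$, are they independent modulo a prime?
\end{quote}

He and Yan \cite[Conjecture 1.2]{HY}, following a conjecture of Sun, predict a positive answer for numerators $\alpha_1u,\dots,\alpha_ru$ with $\alpha_i\in\Z_p^\times$ and $\alpha_i/\alpha_j\notin\Q$.
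They prove the case $r=1$ \cite[Theorem 1.4]{HY}, which gives the analytic form of Greenberg's conjecture for $p=2,3$.
Geng and Zhai \cite{GZ} prove Greenberg's conjecture for a fixed elliptic curve and all large $p$, and Pa\c{s}ol and \c{T}urca\c{s} \cite{PT} obtain an averaged statement for newforms.
These two works avoid the question by finding non-zero sums of small absolute value.
The residual equidistribution theorems of Lee and Sun \cite{LS} and of Constantinescu and Nordentoft \cite{CN} average over the denominator, apart from some Eisenstein cases.

We answer the question for any number of coordinates, every prime and every large $n$, when the numerators are rational functions of $u$ over $\Q$.
To our knowledge, the only cases previously accessible were those, such as rational multiples of $u$, which amount to one coordinate at a higher level.

\subsection{The statements}
\subsubsection{Main Theorem}
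Let $A$ be a finite abelian group. A \textbf{symbol} with values in $A$ is a map $\varphi:\PP^1(\Q)\times\PP^1(\Q)\to A$ which satisfies
$\varphi\{x,y\}+\varphi\{y,z\}=\varphi\{x,z\}$
and is invariant under some principal congruence subgroup $\Gamma(M)$.
The formula $c_\varphi(\gamma)=\varphi\{x,\gamma x\}$ defines a homomorphism $\Gamma(M)\to A$ independent of $x$. The \textbf{period group} of $\varphi$ is
$$P(\varphi):=\bigcap_{M\mid M'}c_\varphi(\Gamma(M'))\subseteq A .$$

Fix a prime $p$. If $\varphi$ is invariant under $z\mapsto z+1$ and $w\in\Q_p$, put
$$[w]_\varphi:=\varphi\{\infty,\widetilde w\},\qquad \widetilde w\in\Z[1/p]\cap(w+\Z_p).$$

\begin{thm}[Main Theorem]\label{thm:main}
For $1\le i\le r$, let $\varphi_i$ be a symbol with values in $A_i$ which is invariant under $z\mapsto z+1$, and let $R_i\in\Q(X)$ be non-constant. Assume that
\begin{itemize}
\item[(M\"ob)] $R_i\neq g\circ R_j$ for all $i\neq j$ and all $g\in\PGL_2(\Q)$.
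\end{itemize}
Let $U\subseteq\Q_p$ be a non-empty open set containing no pole of any $R_i$.
Then, for every sufficiently large $n$, the image of
$$U\longrightarrow A_1\times\dots\times A_r,\qquad u\longmapsto\left(\left[\frac{R_1(u)}{p^n}\right]_{\varphi_1},\dots,\left[\frac{R_r(u)}{p^n}\right]_{\varphi_r}\right)$$
contains a coset of $P(\varphi_1)\times\dots\times P(\varphi_r)$.
\end{thm}

The conclusion is optimal: after shrinking $U$, the image is exactly one coset (Remark \ref{rem:optimal}).
The symbols may coincide, and $p$ may divide their levels and the orders of the $A_i$.

\subsubsection{Application of Theorem \ref{thm:main} I: cusps and newforms}
The first corollary is in the setting of \cite[Conjecture 1.2]{HY}.
Let $\Gamma$ be a congruence subgroup containing $z\mapsto z+1$. Let $\Gamma'\subseteq\Gamma$ be a normal subgroup with finite abelian quotient.
Suppose that $\Gamma'$ contains the stabilizer in $\Gamma$ of every cusp, and that $\Gamma$ is the smallest congruence subgroup containing $\Gamma'$.

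\begin{cor}\label{cor:cusps}
Let $R_i$ and $U$ be as in Theorem \ref{thm:main}. After shrinking $U$, the following holds for all large $n$.
The $\Gamma$-classes of the cusps $R_1(u)/p^n,\dots,R_r(u)/p^n$ do not depend on $u\in U$, and every $r$-tuple of $\Gamma'$-classes above them occurs for some $u\in U$.
\end{cor}

Let $f\in S_2(\Gamma_1(N),\psi)$ be a newform, let $\lambda$ be a prime of its Hecke field, and let $\Z_{f,\lambda}$ be the completed ring of integers.
Let $\varphi_f^\pm$ be the $(\pm)$-part of the modular symbol of $f$, scaled so that its values lie in $\Z_{f,\lambda}$ and one of them is a unit.
We write $[w]_f^\pm$ for $[w]_{\varphi_f^\pm}$.

\begin{cor}\label{cor:newforms}
Let $R_i$ and $U$ be as in Theorem \ref{thm:main}. For $1\le i\le r$, choose a newform $f_i$ of weight two, a prime $\lambda_i$, a sign $\epsilon_i$ and an integer $k_i\ge1$. Assume that
\begin{itemize}
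\item[(Irr)] the residual representation of $f_i$ at $\lambda_i$ is absolutely irreducible for every $i$.
\end{itemize}
Let $A_i\subseteq\Z_{f_i,\lambda_i}/\lambda_i^{k_i}$ be the group generated by the values of $\varphi_{f_i}^{\epsilon_i}$.
Then, for all large $n$, the map $u\mapsto\big([R_i(u)/p^n]^{\epsilon_i}_{f_i}\big)_i$ sends $U$ onto $A_1\times\dots\times A_r$.
\end{cor}

The group $A_i$ contains a unit and is stable under the Fourier coefficients of $f_i$.
It is therefore the whole ring whenever these coefficients generate that ring, for example for elliptic curves.

\subsubsection{Application of Theorem \ref{thm:main} II: $p$-adic $L$-functions}\label{subsubsec:L}
Let $p$ be odd and fix an embedding $\overline\Q\hookrightarrow\overline\Q_p$, which determines $\lambda$.
Suppose that $p\nmid N$ and that $f$ is ordinary, with unit root $\alpha$. The measures of \cite{MTT} are given by
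\begin{equation}\label{eqn:measure}
\mu_f^\pm(a+p^n\Z_p)=\alpha^{-n}\left[\frac{a}{p^n}\right]_f^\pm-\psi(p)\,\alpha^{-n-1}\left[\frac{a}{p^{n-1}}\right]_f^\pm\qquad(a\in\Z_p^\times,\ n\ge1).
\end{equation}
Put $\gamma_0=1+p$, and write $x=\omega(x)\gamma_0^{l(x)}$ for $x\in\Z_p^\times$, where $\omega$ is the Teichm\"uller character.
The branches of the $p$-adic $L$-function and the \textbf{partial $p$-adic $L$-functions} are
\begin{align*}
L_p(f,\omega^i,T)&=\int_{\Z_p^\times}\omega^i(x)(1+T)^{l(x)}\,d\mu_f^{\pm}\qquad(\pm1=(-1)^i),\\
Z_f^\pm(T)&=\int_{1+p\Z_p}(1+T)^{l(x)}\,d\mu_f^\pm .
\end{align*}
A bar denotes reduction modulo $\lambda$. We view the reductions in $\F[[T]]$ for a large enough finite field $\F$.

The series above depend on the choice of $\gamma_0$, and their functional equation involves a $p$-adic power of $1+T$.
A meaningful transcendence statement should be insensitive to both.
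We therefore let $\mathcal A\subset\F[[T]]$ be the $\F$-span of all the series
$$(1+T)^c\,g\big((1+T)^d-1\big),$$
where $c\in\Z_p$, $d\in\Z_p^\times$, and $g\in\F[[T]]$ is algebraic over $\F(T)$.

\begin{thm}\label{thm:L}
Let $p$ be odd. Let $f_1,\dots,f_h$ be ordinary newforms of weight two and level prime to $p$, whose residual representations are absolutely irreducible and pairwise non-isomorphic over $\F$.
If the polynomials $Q_{j,e}^\pm\in\F[T]$ are not all zero, then
$$\sum_{j=1}^h\sum_{\pm}\sum_{e=0}^{E}Q^\pm_{j,e}(T)\,\overline{Z}{}^\pm_{f_j}(T)^{p^e}\notin\mathcal A .$$
In particular, this sum is transcendental over $\F(T)$, and remains so after multiplication by $(1+T)^c$ for any $c\in\Z_p$.
\end{thm}

\begin{cor}\label{cor:branches}
Let $f$ be as in Theorem \ref{thm:L}. Then $\overline L_p(f,\omega^i,T)\notin\mathcal A$ for at least one even $i$ and at least one odd $i$. If $p=3$, this holds for every $i$.
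\end{cor}
\begin{proof}
The sum of the branches with $(-1)^i=\pm1$ is $(p-1)Z_f^\pm$.
\end{proof}

The non-vanishing of $\overline Z{}_f^\pm$ already follows from the single-coordinate theorem of \cite{HY}.
Each further power of Frobenius in Theorem \ref{thm:L} uses a further coordinate in Theorem \ref{thm:main}.
Questions of this type for Kubota--Leopoldt series were studied by Sinnott \cite{Si} and by Angl\`es and Ranieri \cite{AR}.

\subsubsection{What is not proved}
Theorem \ref{thm:main} falls short of Greenberg's conjecture for $p\ge5$, and of \cite[Conjecture 1.2]{HY} itself for $r\geq2$.
Our proof starts from a point of the curve $(R_1,\dots,R_r)$ with non-zero rational coordinates, and the line $(\eta u)_\eta$ has no such point when $p\geq 5$.

This line is a $p$-adic limit of curves to which the theorem applies.
Indeed, let $g$ be a primitive root modulo $p$, and choose positive integers $m_i\equiv i \pmod{p-1}$ with $m_i\equiv1\pmod{p^k}$. Then
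$u^{m_i}\equiv\omega(g)^{i-1}u\pmod{p^{k+1}}$ for $u\in g+p\Z_p$.
However, the values of $n$ provided by the theorem may be much larger than $k$, so we cannot pass to the limit.

\subsection{The main idea, the reduction of proof, and the organization}
We look only at those $u$ which are very close to one rational number $x$.
The three-term relation for modular symbols gives an exact formula
$$\left[\frac{R_i(x+p^nz)}{p^n}\right]_{\varphi_i}=[z]_{\psi_{i,n}}\qquad(z\in\Q_p\text{ fixed},\ n\gg0),$$
where $\psi_{i,n}$ is another symbol, depending periodically on $n$.
All $r$ coordinates are now evaluated at the \emph{same} point $z$. They form a single symbol $\Psi_n=(\psi_{1,n},\dots,\psi_{r,n})$, and the proof reduces to two statements.
\begin{enumerate}
\item The values $[z]_\Psi$ of one symbol contain a coset of $P(\Psi)$ (Proposition \ref{prop:single}).
\item For a suitable $x$, we have $P(\Psi_n)=\prod_iP(\varphi_i)$ for all $n$ (Proposition \ref{prop:periods}).
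\end{enumerate}
Each $\psi_{i,n}$ is a difference of two translates of $\varphi_i$ by matrices that depend rationally on $x$.
Under Condition (M\"ob) we can choose $x$ so that any two of these $2r$ matrices define different maximal compact subgroups of $\SL_2(\Q_\ell)$ at some prime $\ell$.
Ihara's lemma then separates the terms, which gives (2).

Some ingredients are borrowed.
Statement (1) is a variant of \cite[Theorem 1.4]{HY}. We take from there the idea of realizing values as differences of two period maps, and the use of the congruence subgroup property together with the metaplectic kernel.
Lemma \ref{lem:reciprocity} is a form of Rademacher's three-term reciprocity law \cite{Ra}; see \cite{No} for reciprocity laws for cusp forms.
The new steps are the passage from a curve to the single symbol $\Psi_n$ and statement (2).

In \S\ref{sec:setup}, we fix notation.
In \S\ref{sec:ihara}, we prove the version of Ihara's lemma that we need.
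In \S\ref{sec:near}, we compute symbols near a rational point and prove (1).
In \S\ref{sec:many}, we prove (2) and Theorem \ref{thm:main}.
In \S\ref{sec:L}, we treat newforms and their $p$-adic $L$-functions, and \S\ref{sec:examples} contains examples.

\section{Setup and remarks on the conditions in Theorem \ref{thm:main}}\label{sec:setup}
\subsection{The adelic action}
Put
$$\nn(w)=\begin{pmatrix}1&w\\0&1\end{pmatrix},\qquad \nb(w)=\begin{pmatrix}1&0\\w&1\end{pmatrix},\qquad \dd(b)=\begin{pmatrix}b&0\\0&1\end{pmatrix}.$$
Let $\mathcal S(A)$ be the group of symbols with values in $A$. The group $\GL_2(\Q)$ acts on the right by $(\varphi|h)\{x,y\}=\varphi\{hx,hy\}$.

Let $\A_f$ be the finite adeles and $K(M)\subseteq\SL_2(\widehat\Z)$ the closure of $\Gamma(M)$.
If $\varphi$ is $\Gamma(M)$-invariant and $g\in\SL_2(\A_f)$, choose $\gamma\in\SL_2(\Q)\cap K(M)g$ by strong approximation and put $\varphi|g=\varphi|\gamma$.
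This is a right action of $\SL_2(\A_f)$ with open stabilizers, and
\begin{equation}\label{eqn:compatible}
\varphi|h|g=\varphi|(hgh^{-1})|h\qquad(h\in\GL_2(\Q),\ g\in\SL_2(\A_f)).
\end{equation}
We write $G_\ell=\SL_2(\Q_\ell)\subset\SL_2(\A_f)$. A subscript $p$ on a matrix means that it is placed in $G_p$.
For $\gamma\in\SL_2(\Q)$ we write $\gamma=\gamma_p\gamma^{(p)}$, where $\gamma^{(p)}$ is the component away from $p$.

\subsection{Boundary symbols}
We call $\varphi$ a \textbf{boundary symbol} if $c_\varphi$ vanishes on some $\Gamma(M)$.
Boundary symbols form a subgroup stable under both actions. We write $\Sb(A)$ for the quotient of $\mathcal S(A)$ by this subgroup.
As $A$ is finite, $P(\varphi)=c_\varphi(\Gamma(M))$ for all sufficiently divisible $M$. Hence, for a character $\chi:A\to\Q/\Z$,
\begin{equation}\label{eqn:dual}
\chi(P(\varphi))=0\iff\chi\circ\varphi\text{ is a boundary symbol}.
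\end{equation}

\subsection{The function $[w]_\varphi$}
For an arbitrary symbol $\varphi$ and $w\in\Q_p$, define
$$[w]_\varphi:=(\varphi|\nn(w)_p)\{\infty,0\}.$$
If $\varphi$ is fixed by $\nn(1)$, it is fixed by $\nn(\widehat\Z)$, and this agrees with the definition in the introduction.
From the definition and \eqref{eqn:compatible} we get
\begin{equation}\label{eqn:rules}
[w+w']_\varphi=[w]_{\varphi|\nn(w')_p},\qquad [bw]_\varphi=[w]_{\varphi|\dd(b)}\quad(b\in\Q^\times).
\end{equation}
In particular, $w\mapsto[w]_\varphi$ is invariant under translation by an open subgroup of $\Q_p$.

\subsection{Remarks on the conditions}
\begin{rem}[M\"ob]
Some condition of this kind is necessary. For a newform on $\Gamma_0(N)$ with $p\nmid N$, the Fricke involution shows that $[u/p^n]^\pm_f$ and $[R(u)/p^n]^\pm_f$ agree up to a fixed sign for $u\in\Z_p^\times$, where $R(X)=-1/(NX)$.
\end{rem}

\begin{rem}[Optimality]\label{rem:optimal}
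Choose $M$ divisible by $p$ with $P(\varphi_i)=c_{\varphi_i}(\Gamma(M))$ for all $i$.
Shrink $U$ so that no $R_i$ vanishes on $U$ and $R_i(u)/R_i(u')\in1+M\Z_p$ for all $u,u'\in U$.
For large $n$, the classes of $R_i(u)/p^n$ and $R_i(u')/p^n$ modulo $\Z_p$ are then represented by reduced fractions $a/p^m$ and $a'/p^m$ with $a\equiv a'\pmod M$.
Primitive vectors which are congruent modulo $M$ are $\Gamma(M)$-equivalent \cite[Lemma 1.41]{Sh}.
So these two cusps are $\Gamma(M)$-equivalent, and the image in Theorem \ref{thm:main} lies in one coset of $\prod_i P(\varphi_i)$.
\end{rem}

\section{A quick review of Ihara's lemma}\label{sec:ihara}
We use the following three classical results.

\begin{thm}\label{thm:classical}
Let $\ell$ be a prime.
\begin{enumerate}
\item \textup{(Mennicke \cite{Me}, Serre \cite{Se})} The profinite completion of $\SL_2(\Z[1/\ell])$ is $\prod_{q\neq\ell}\SL_2(\Z_q)$.
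\item \textup{(Moore \cite{Mo}; see also \cite{PR})} A topological central extension of $\SL_2(\A_f)$ by $\mathbb R/\Z$ which splits over $\SL_2(\Q)$ is split.
\item \textup{(Tits; see \cite{Pr})} Every proper open subgroup of $G_\ell$ is compact.
\end{enumerate}
\end{thm}

\begin{prop}[Ihara's lemma]\label{prop:ihara}
If $v\in\Sb(A)$ is non-zero, then its stabilizer in $G_\ell$ is compact for every prime $\ell$.
\end{prop}
\begin{proof}
Let $\widehat G$ be the completion of $\SL_2(\Q)$ for the topology defined by all subgroups of finite index in $\SL_2(\Z)$. There is an exact sequence
$$1\to C\to\widehat G\to\SL_2(\A_f)\to1$$
with $C$ profinite.
For a symbol $\varphi$, extend $c_\varphi$ continuously to the closure of $\Gamma(M)$ in $\widehat G$ and restrict it to $C$.
The restriction is trivial exactly when $\varphi$ is a boundary symbol.
Since $c_{\varphi|g}(\gamma)=c_\varphi(g\gamma g^{-1})$ for $g\in\SL_2(\Q)$, we obtain an $\SL_2(\A_f)$-equivariant injection $\Sb(A)\hookrightarrow\mathrm{Hom}_{\mathrm{cts}}(C,A)$.
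By Theorem \ref{thm:classical}.(3), it suffices to show that no non-trivial continuous character of $C$ is fixed by $G_\ell$.

Let $C_0$ be the intersection of the kernels of the characters fixed by $G_\ell$. It is normal in $\widehat G$. Put $H=\widehat G/C_0$ and $C'=C/C_0$.
Let $H_\ell$ and $H^\ell$ be the preimages in $H$ of $G_\ell$ and of $\SL_2(\A_f^{(\ell)})$. Then $C'$ is central in $H_\ell$.
Let $D$ be the closure of the commutator subgroup of $H_\ell$. It is normal in $H$, and $H_\ell=DC'$ because $G_\ell$ is perfect.

Thus $H/D$ is an extension of $\SL_2(\A_f^{(\ell)})$ by the profinite group $H_\ell/D$.
The preimage of $\prod_{q\ne\ell}\SL_2(\Z_q)$ in $H/D$ is an open profinite subgroup, and the image of $\SL_2(\Z[1/\ell])$ is dense in it.
By Theorem \ref{thm:classical}.(1), $H_\ell/D$ is trivial. Hence $C'\subseteq D$.

For $x\in H^\ell$, the map $y\mapsto xyx^{-1}y^{-1}$ sends $H_\ell$ into its central subgroup $C'$.
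It is therefore a homomorphism, and it is trivial on $D$. So $H^\ell$ centralizes $C'$, and $C'$ is central in $H=H_\ell H^\ell$.

By Theorem \ref{thm:classical}.(2), every continuous character of $C'$ extends to a continuous character of $H$.
The extension is trivial on the dense perfect subgroup $\SL_2(\Q)$. Therefore $C'=1$.
\end{proof}

By a \textbf{vertex group} at $\ell$ we mean a subgroup $h^{-1}\SL_2(\Z_\ell)h$ with $h\in\GL_2(\Q_\ell)$.
These are maximal compact subgroups of $G_\ell$. The matrices $h$ and $h'$ give the same one if and only if the image of $h'h^{-1}$ lies in $\PGL_2(\Z_\ell)$.

\begin{lem}\label{lem:separation}
Let $v_1+\dots+v_m=0$ in $\Sb(A)$. Let $\ell_2,\dots,\ell_m$ be distinct primes.
Suppose that for each $j\ge2$ there are distinct vertex groups $K_j$, $K_j'$ at $\ell_j$ such that $K_j$ fixes $v_1$ and $K_j'$ fixes $v_j$. Then $v_1=0$.
\end{lem}
\begin{proof}
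Suppose that $v_1\ne0$. By Proposition \ref{prop:ihara}, a non-zero class is not fixed by two distinct vertex groups at the same prime.
So there is $g_2\in K_2'$ with $v_1|(g_2-1)\neq0$. This class is still fixed by $K_3,\dots,K_m$, since the primes are distinct.
Continuing, we find $g_j\in K_j'$ with $v_1|(g_2-1)\cdots(g_m-1)\ne0$.
The factors commute, so their product kills $v_2,\dots,v_m$. This contradicts $v_1+\dots+v_m=0$.
\end{proof}

\begin{lem}\label{lem:dilation}
Let $\F$ be a finite field, let $v\in\Sb(\F)$ be non-zero, and let $b>1$ be an integer. Then the classes $v|\dd(b^t)$, $t\in\Z$, are linearly independent over $\F$.
\end{lem}
\begin{proof}
Otherwise they span a finite-dimensional space. Let $\ell\mid b$. Some open subgroup $K\subset G_\ell$ fixes this space pointwise.
Then $v$ is fixed by $\dd(b^t)K\dd(b^{-t})$ for all $t$. The union of these groups is unbounded, which contradicts Proposition \ref{prop:ihara}.
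\end{proof}

\section{Modular symbols near a rational point}\label{sec:near}
\subsection{The reciprocity formula}
For a symbol $\varphi$ and $\delta\in\Q^\times$, define
\begin{equation}\label{eqn:tau}
\tau_\delta\varphi:=\varphi\big|\nn(-\delta)^{(p)}-\varphi\big|\big(\nn(-\delta)\nb(1/\delta)\big)^{(p)} .
\end{equation}
The right side makes sense for every idele $\delta$ away from $p$ and $\infty$, and is locally constant in it.
The powers of $p$ lie in the compact group $\prod_{q\ne p}\Z_q^\times$. Hence
\begin{equation}\label{eqn:periodic}
n\longmapsto\tau_{p^{-n}\delta}\,\varphi\quad\text{is a periodic function of }n\in\Z .
\end{equation}

\begin{lem}\label{lem:reciprocity}
Let $\varphi$ be a symbol and let $w\in\Q_p$. For every $\delta\in\Q^\times$ with $|\delta|_p$ large enough in terms of $\varphi$ and $w$,
$$[\delta+w]_\varphi=[w]_{\tau_\delta\varphi}.$$
\end{lem}
\begin{proof}
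Take $|\delta|_p$ so large that $\nb(1/\delta)_p$ fixes $\varphi|\nn(w)_p$. Put $\xi=\varphi|\nn(w)_p\,\nn(-\delta)^{(p)}$.
Then $\xi|\nn(\delta)=\varphi|\nn(w+\delta)_p$, so
$$[\delta+w]_\varphi=\xi\{\infty,\delta\}=\xi\{\infty,0\}-\xi\{\delta,0\}.$$
The matrix $\nb(1/\delta)$ sends $\infty$ to $\delta$ and fixes $0$. Hence $\xi\{\delta,0\}=(\xi|\nb(1/\delta))\{\infty,0\}$. By the choice of $\delta$,
$$\xi|\nb(1/\delta)=\varphi\big|\nn(w)_p\big(\nn(-\delta)\nb(1/\delta)\big)^{(p)} .$$
Elements of $G_p$ commute with elements away from $p$, so $\xi-\xi|\nb(1/\delta)=(\tau_\delta\varphi)|\nn(w)_p$. Evaluating at $\{\infty,0\}$ gives the lemma.
\end{proof}

\subsection{One coordinate}
\begin{prop}\label{prop:single}
For every symbol $\varphi$, the set $\{[w]_\varphi:w\in\Q_p\}$ contains a coset of $P(\varphi)$.
\end{prop}
\begin{proof}
Let $\delta\in\Q^\times$. By Lemma \ref{lem:reciprocity} and \eqref{eqn:periodic}, we have $[p^{-n}\delta]_\varphi=(\tau_\delta\varphi)\{\infty,0\}$ for a suitable large $n$.
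So it suffices to show that the elements $(\tau_\delta\varphi)\{\infty,0\}$ cover a coset of $P(\varphi)$.

Put
$$\varphi'_\delta=\varphi|\nn(\delta)_p,\qquad\varphi''_\delta=\varphi|\nb(-1/\delta)_p\,\nn(\delta)_p .$$
Substitute $\gamma^{(p)}=\gamma_p^{-1}\gamma$ in \eqref{eqn:tau}. The matrix $\nn(-\delta)$ sends $(\infty,0)$ to $(\infty,-\delta)$, and $\nn(-\delta)\nb(1/\delta)$ sends it to $(0,-\delta)$. Therefore
\begin{equation}\label{eqn:value}
\begin{split}
(\tau_\delta\varphi)\{\infty,0\}&=\varphi'_\delta\{\infty,-\delta\}-\varphi''_\delta\{0,-\delta\}\\
&=(\varphi'_\delta-\varphi''_\delta)\{\infty,-\delta\}+\varphi''_\delta\{\infty,0\}.
\end{split}
\end{equation}

There are finitely many characters $\chi$ of $A$. By Proposition \ref{prop:ihara}, we can choose $\delta_0=p^k$ with $k$ so large that $\nb(-1/\delta_0)_p$ moves the class of $\chi\circ\varphi$ whenever this class is non-zero.
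Put $\xi=\varphi'_{\delta_0}-\varphi''_{\delta_0}$. Then $\chi\circ\xi$ is a boundary symbol if and only if $\chi\circ\varphi$ is. By \eqref{eqn:dual}, $P(\xi)=P(\varphi)$.

The symbols $\varphi'_\delta$ and $\varphi''_\delta$ are constant for $\delta$ in a neighbourhood $V$ of $\delta_0$ in $\Q_p^\times$.
Choose $M$ such that $\xi$ is $\Gamma(M)$-invariant and $-\gamma(-\delta_0)\in V$ for all $\gamma\in\Gamma(M)$. The second condition holds once $M$ is divisible by a high power of $p$.
For $\delta=-\gamma(-\delta_0)$, the value \eqref{eqn:value} equals
$$\xi\{\infty,-\delta_0\}+\varphi''_{\delta_0}\{\infty,0\}+c_\xi(\gamma).$$
Since $c_\xi(\Gamma(M))\supseteq P(\xi)=P(\varphi)$, the proposition follows.
\end{proof}

\section{From one coordinate to many}\label{sec:many}
Keep the notation of Theorem \ref{thm:main}, and let $M$ be such that every $\varphi_i$ is $\Gamma(M)$-invariant.

\subsection{The choice of a rational point}
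Let $J=\{1,\dots,r\}\times\{1,2\}$. Define $h_j\in\GL_2(\Q(X))$ for $j\in J$ by
$$h_{(i,1)}=\nn(-R_i)\,\dd(R_i'),\qquad h_{(i,2)}=\nn(-R_i)\,\nb(1/R_i)\,\dd(R_i'),$$
where $R_i'$ is the derivative of $R_i$.

\begin{lem}\label{lem:point}
There exist $x\in U\cap\Q$ and distinct primes $\ell_{jk}\nmid pM$, one for each ordered pair $j\ne k$ in $J$, with the following properties.
\begin{enumerate}
\item $R_i(x)$ and $R_i'(x)$ lie in $\Q^\times$ for all $i$.
\item The image of $h_j(x)h_k(x)^{-1}$ does not lie in $\PGL_2(\Z_{\ell_{jk}})$.
\end{enumerate}
\end{lem}
\begin{proof}
We first show that the image of $h_jh_k^{-1}$ in $\PGL_2(\Q(X))$ is not constant for $j\neq k$.
Both $h_{(i,1)}$ and $h_{(i,2)}$ send $0$ to $-R_i$. The first fixes $\infty$ and the second sends $\infty$ to $0$.
Suppose that $h_{(i,e)}=g\,h_{(i',e')}$ in $\PGL_2(\Q(X))$ with $g\in\PGL_2(\Q)$. Then $-R_i=g(-R_{i'})$, so $i=i'$ by Condition (M\"ob).
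As $R_i$ is non-constant, $g=1$. Comparing the images of $\infty$ gives $e=e'$.

Fix $j\ne k$. Represent $h_jh_k^{-1}$ by a matrix $\Theta$ of integral binary forms of the same degree $d$ with no common factor over $\Q$. By the first paragraph, $d\ge1$.
For all large primes $\ell$, the entries of $\Theta$ have no common zero in $\PP^1(\F_\ell)$.
On the other hand, $\det\Theta$ is a non-zero form of degree $2d$, so it has a zero in $\PP^1(\F_\ell)$ for infinitely many $\ell$.

Take a prime $\ell$ with both properties, and a point of $\PP^1(\Q_\ell)$ reducing to such a zero, written in coprime coordinates.
There $\Theta$ is an integral matrix with a unit entry and non-unit determinant. If the determinant is non-zero, the image of this matrix is not in $\PGL_2(\Z_\ell)$.
Thus (2) holds on a non-empty open subset of $\Q_\ell$.

Choose distinct such primes $\ell_{jk}\nmid pM$. By weak approximation, infinitely many $x\in\Q$ lie in $U$ and in all these open sets. Condition (1) excludes only finitely many of them.
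\end{proof}

\subsection{The period group}
Fix $x$ as in Lemma \ref{lem:point}, and put $a_i=R_i(x)$ and $b_i=R_i'(x)$. Define
$$\psi_{i,n}:=(\tau_{p^{-n}a_i}\,\varphi_i)\big|\dd(b_i),\qquad\Psi_n:=(\psi_{1,n},\dots,\psi_{r,n}).$$
Then $\Psi_n$ is a symbol with values in $\prod_iA_i$. By \eqref{eqn:periodic}, only finitely many distinct $\Psi_n$ occur.

\begin{prop}\label{prop:periods}
For every $n$, we have $P(\Psi_n)=\prod_iP(\varphi_i)$.
\end{prop}
\begin{proof}
Let $\chi=(\chi_i)_i$ be a character of $\prod_iA_i$, with values in a finite subgroup $A\subset\Q/\Z$.
By \eqref{eqn:dual}, we must show that $\chi\circ\Psi_n$ is a boundary symbol if and only if every $\chi_i\circ\varphi_i$ is. The ``if'' direction is clear.

Let $w_i\in\Sb(A)$ be the class of $\chi_i\circ\varphi_i$, and put $\delta_i=p^{-n}a_i$. The class of $\chi\circ\Psi_n$ is $\sum_{j\in J}v_j$, where
$$v_{(i,1)}=w_i\big|\nn(-\delta_i)^{(p)}\big|\dd(b_i),\qquad v_{(i,2)}=-\,w_i\big|\big(\nn(-\delta_i)\nb(1/\delta_i)\big)^{(p)}\big|\dd(b_i).$$
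Put $H_j=\dd(p^{-n})\,h_j(x)\,\dd(p^n)$. Then
$$H_{(i,1)}=\nn(-\delta_i)\dd(b_i),\qquad H_{(i,2)}=\nn(-\delta_i)\nb(1/\delta_i)\dd(b_i).$$
For $\ell\nmid pM$, the class $w_i$ is fixed by $\SL_2(\Z_\ell)$. Hence $v_j$ is fixed by the vertex group $H_j^{-1}\SL_2(\Z_\ell)H_j$.

Let $j\neq k$ and $\ell=\ell_{jk}$. The matrix $H_jH_k^{-1}$ is conjugate to $h_j(x)h_k(x)^{-1}$ by $\dd(p^n)\in\GL_2(\Z_\ell)$.
By Lemma \ref{lem:point}.(2), the vertex groups attached to $H_j$ and $H_k$ at $\ell$ are distinct.
If $\sum_jv_j=0$, then Lemma \ref{lem:separation} shows that every $v_j$ is zero. Therefore every $w_i$ is zero.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Propositions \ref{prop:single} and \ref{prop:periods} to each of the finitely many $\Psi_n$.
We obtain a finite set $Y\subset\Q_p$, independent of $n$, such that $\{[z]_{\Psi_n}:z\in Y\}$ contains a coset of $\prod_iP(\varphi_i)$ for every $n$.

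Let $z\in Y$ and put $u=x+p^nz$. For large $n$ we have $u\in U$, and Taylor's formula gives
$$\frac{R_i(u)}{p^n}=p^{-n}a_i+b_iz+\varepsilon_{i,n}(z),$$
where $\varepsilon_{i,n}(z)\to0$ in $\Q_p$ as $n\to\infty$.
Since $[\,\cdot\,]_{\varphi_i}$ is invariant under an open subgroup of $\Q_p$, the last term can be dropped for large $n$.
Lemma \ref{lem:reciprocity} and \eqref{eqn:rules} now give, for all large $n$ and all $z\in Y$,
$$\left[\frac{R_i(u)}{p^n}\right]_{\varphi_i}=\big[p^{-n}a_i+b_iz\big]_{\varphi_i}=[b_iz]_{\tau_{p^{-n}a_i}\varphi_i}=[z]_{\psi_{i,n}} .$$
So the image of $U$ contains $\{[z]_{\Psi_n}:z\in Y\}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cusps}]
Put $\Delta=\Gamma/\Gamma'$. Choose a representative $y$ of each $\Gamma$-orbit of cusps, and let $\beta(\gamma y)$ be the image of $\gamma$ in $\Delta$.
This is well defined because $\Gamma'$ contains the stabilizers.
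Then $\varphi\{y_1,y_2\}=\beta(y_2)-\beta(y_1)$ is a $\Gamma$-invariant symbol, and $c_\varphi$ is the projection to $\Delta$.
We have $P(\varphi)=\Delta$, because $\Gamma'\,\Gamma(M)=\Gamma$ whenever $\Gamma(M)\subseteq\Gamma$.

Two $\Gamma$-equivalent cusps are $\Gamma'$-equivalent if and only if $\varphi\{\infty,\cdot\,\}$ takes the same value on them.
Shrink $U$ as in Remark \ref{rem:optimal}, with $\Gamma(M)\subseteq\Gamma$, and apply Theorem \ref{thm:main} with every $\varphi_i$ equal to $\varphi$.
\end{proof}

\section{From modular symbols to $p$-adic $L$-functions}\label{sec:L}
\subsection{Newforms}
The next two lemmas are standard.

\begin{lem}\label{lem:boundary}
Let $\varphi$ be a $\Gamma_1(N)$-invariant boundary symbol. There is an integer $M$ such that $\varphi|T_\ell=(\ell+1)\varphi$ for all primes $\ell\equiv1\pmod M$.
\end{lem}
\begin{proof}
Take $M$ divisible by $N$ with $c_\varphi(\Gamma(M))=0$. For $\ell\equiv1\pmod M$, the operator $T_\ell$ is the sum of the matrices
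$\left(\begin{smallmatrix}\ell&0\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&Mj\\0&\ell\end{smallmatrix}\right)$ with $0\le j<\ell$.
Each such matrix $g$ is congruent to $1$ modulo $M$ and sends a primitive vector to $1$ or $\ell$ times a primitive vector.
So $gy$ is $\Gamma(M)$-equivalent to $y$ for every cusp $y$. Hence $\varphi\{y,gy\}=0$ and $\varphi|g=\varphi$.
\end{proof}

\begin{lem}\label{lem:chebotarev}
If the residual representation $\overline\rho$ of $f$ at $\lambda$ is absolutely irreducible, then for every $M$ there is a prime $\ell\equiv1\pmod M$ with $a_\ell(f)\not\equiv\ell+1\pmod\lambda$.
\end{lem}
\begin{proof}
We may assume that $M$ is divisible by $N$ and by the residue characteristic.
If there is no such $\ell$, then by Chebotarev's theorem every element of $\overline\rho(G_{\Q(\mu_M)})$ has characteristic polynomial $(X-1)^2$.
The restriction of $\overline\rho$ to $G_{\Q(\mu_M)}$ is semisimple by Clifford's theorem, so it is trivial by the Brauer--Nesbitt theorem. Then $\overline\rho$ has abelian image, a contradiction.
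\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:newforms}]
Let $\varphi_i$ be the reduction of $\varphi_{f_i}^{\epsilon_i}$, viewed as a symbol with values in $A_i$. By Theorem \ref{thm:main}, it suffices to show that $P(\varphi_i)=A_i$.
Suppose that $\chi\circ\varphi_i$ is a boundary symbol. By the two lemmas, there is a prime $\ell$ such that $t=a_\ell(f_i)-\ell-1$ is a unit and $\chi\circ(t\varphi_i)=0$.
Multiplication by $t$ is an automorphism of $A_i$, so $\chi=0$. Now apply \eqref{eqn:dual}.
\end{proof}

For the rest of this section, assume the hypotheses of Theorem \ref{thm:L}. Let $\alpha_j$ and $\psi_j$ be the unit root and the character of $f_j$.
Let $\sigma_j^\pm\in\mathcal S(\F)$ be the reduction of
$$\varphi_{f_j}^\pm-\psi_j(p)\,\alpha_j^{-1}\,\varphi_{f_j}^\pm|\dd(p).$$
Then \eqref{eqn:measure} and \eqref{eqn:rules} give
\begin{equation}\label{eqn:stabilized}
\overline\mu{}_{f_j}^\pm(a+p^n\Z_p)=\alpha_j^{-n}\,[a/p^n]_{\sigma_j^\pm}.
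\end{equation}

\begin{lem}\label{lem:independent}
The classes of the symbols $\sigma_j^\pm|\dd(\gamma_0^t)$, for all $j$, both signs and all $t\ge0$, are linearly independent in $\Sb(\F)$.
\end{lem}
\begin{proof}
Suppose that a linear combination $\sum_j\xi_j$ is a boundary symbol, where $\xi_j$ collects the terms coming from $f_j$.
All the $\xi_j$ are invariant under some $\Gamma_1(N')$, and $\xi_j|T_\ell=a_\ell(f_j)\xi_j$ for $\ell\nmid N'$.
These systems of eigenvalues are pairwise distinct in $\F$.
By Lemma \ref{lem:boundary}, there is $M$ such that $\sum_j(a_\ell(f_j)-\ell-1)\xi_j=0$ for all primes $\ell\equiv1\pmod M$.
Eigenvectors for distinct systems are independent, so each term vanishes. By Lemma \ref{lem:chebotarev}, $\xi_j=0$ for all $j$.

The action of $\dd(-1)$ separates the two signs.
The reduction of $\varphi_{f_j}^\pm$ is not a boundary symbol, by Lemmas \ref{lem:boundary} and \ref{lem:chebotarev}.
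Lemma \ref{lem:dilation} with $b=p$ shows that $\sigma_j^\pm$ is not one either. The same lemma with $b=\gamma_0$ shows that all the coefficients vanish.
\end{proof}

\subsection{Counting patterns}
Identify $\F[[T]]$ with the ring of $\F$-valued measures on $1+p\Z_p$, so that $1+T$ is the Dirac measure at $\gamma_0$.
Write $U_m=1+p^m\Z_p$. For a measure $\nu$ and $s\ge1$, let $\mathcal N_s(\nu)$ be the number of distinct functions
$$\Z/p^s\Z\longrightarrow\F,\qquad t\longmapsto\nu\big(y(1+p^mt)U_{m+s}\big),$$
obtained as $y$ runs over $U_1$ and $m$ over the integers $\geq s$. We call these functions the \textbf{patterns} of $\nu$ of depth $s$.

\begin{lem}\label{lem:christol}
If $\nu\in\mathcal A$, then $\log\mathcal N_s(\nu)=O(s)$.
\end{lem}
\begin{proof}
Since $\mathcal N_s(\nu+\nu')\le\mathcal N_s(\nu)\,\mathcal N_s(\nu')$, we may assume that $\nu=(1+T)^cg((1+T)^d-1)$ with $g$ algebraic.
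Write $g=\sum_{0\le b<p^k}T^bg_{k,b}(T^{p^k})$.
Christol's theorem \cite{Ch} states that $g$ is algebraic over $\F(T)$ if and only if the set of all the series $g_{k,b}$ is finite.
Now write
$$g=\sum_{0\le b<p^k}(1+T)^b\,g^*_{k,b}(T^{p^k}).$$
Each $g^*_{k,b}$ is an $\F_p$-linear combination of the $g_{k,b'}$. So the $g^*_{k,b}$ also form a finite set, say of cardinality $S$.

View $g$ as a measure on $\Z_p$ through the coordinate $l$. As $(1+T)^{p^k}=1+T^{p^k}$, the series $g^*_{k,b}$ is the pullback of this measure by $z\mapsto b+p^kz$.
The measure $\nu$ is the image of $g$ under $z\mapsto c+dz$.
For $m\ge s$ we have $l(1+p^mt)\equiv\rho\,p^{m-1}t\pmod{p^{m-1+s}}$, where $\rho=p/\log_p\gamma_0$ is a unit.
Hence every pattern of $\nu$ of depth $s$ has the form
$$t\longmapsto g^*_{m-1,b}\big(z+d^{-1}\rho\,t+p^s\Z_p\big)$$
for some $b$ and some $z\in\Z/p^s\Z$. Thus $\mathcal N_s(\nu)\le Sp^s$.
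\end{proof}

For $\xi\in\mathcal S(\F)$ fixed by $\nn(1)$, let $\xi^{[s]}=\big(\xi|\nn(t/p^s)_p\big)_{t\in\Z/p^s\Z}$.
It is a symbol with values in the group of functions $\Z/p^s\Z\to\F$, and it is fixed by $\nn(1)$.

\begin{lem}\label{lem:growth}
If $\xi$ is not a boundary symbol, there is $s_0$ such that $\dim_{\F_p}P(\xi^{[s]})>p^{s-s_0}$ for all $s\ge s_0$.
\end{lem}
\begin{proof}
Choose an $\F_p$-linear map $\chi:\F\to\F_p$ such that the class $v\in\Sb(\F_p)$ of $\chi\circ\xi$ is non-zero.
By Proposition \ref{prop:ihara}, there is $s_0\ge1$ with $v|(\nn(p^{-s_0})_p-1)\ne0$.
Let $s\ge s_0$ and $W=\nn(p^{-s})_p-1$. In characteristic $p$ we have $W^{p^{k}}=\nn(p^{k-s})_p-1$.
So $v|W^{p^{s-s_0}}\neq0$ and $v|W^{p^s}=0$. It follows that the classes $v|W^k$ with $0\le k\le p^{s-s_0}$ are linearly independent.
Each of them is the class of a linear functional applied to $\xi^{[s]}$. By \eqref{eqn:dual}, these functionals remain independent on $P(\xi^{[s]})$.
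\end{proof}

\subsection{Proof of Theorem \ref{thm:L}}
\begin{proof}[Proof of Theorem \ref{thm:L}]
Let $\nu$ be the sum in the theorem. Write
$$Q^\pm_{j,e}=\sum_{c=0}^{B}\kappa^\pm_{j,e,c}\,(1+T)^c,$$
and choose $e_0,c_0$ such that some $\kappa^\pm_{j,e_0,c_0}$ is non-zero. Fix an integer $c_1\ge B$ with $c_1\equiv c_0\pmod{p^E}$.

We first compute $\nu$ on the ball $\gamma_0^{c_1}u^{p^E}U_{n+E}$, where $u\in U_1$ and $n$ is a positive multiple of $|\F^\times|$.
The $p^e$-th power of a measure is obtained by raising its values to the $p^e$-th power and pushing it forward by $y\mapsto y^{p^e}$.
The preimage in $U_1$ of $\gamma_0^{c_1-c}u^{p^E}U_{n+E}$ under this map is empty unless $c\equiv c_1\pmod{p^e}$. In that case it is
$$\gamma_0^{(c_1-c)/p^e}\,u^{p^{E-e}}\,U_{n+E-e}.$$
Put $R_e(X)=X^{p^{E-e}}/p^{E-e}$ and
$$\xi_e=\sum_{j,\pm}\ \sum_{c\equiv c_1\ (\mathrm{mod}\ p^e)}\kappa^\pm_{j,e,c}\left(\alpha_j^{-(E-e)}\,\sigma_j^\pm\big|\dd\big(\gamma_0^{(c_1-c)/p^e}\big)\right)^{p^e},$$
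where the $p^e$-th power is applied to the values of the symbol. Then \eqref{eqn:stabilized} and \eqref{eqn:rules} give
\begin{equation}\label{eqn:ball}
\nu\big(\gamma_0^{c_1}u^{p^E}U_{n+E}\big)=\sum_{e=0}^E\left[\frac{R_e(u)}{p^n}\right]_{\xi_e}.
\end{equation}
Each $\xi_e$ is fixed by $\nn(1)$, because $c\le c_1$.
Applying the inverse of the $p^{e_0}$-th power map to the values of $\xi_{e_0}$, we see from Lemma \ref{lem:independent} that $\xi_{e_0}$ is not a boundary symbol.

Now fix $s\geq1$, and let $u\in U_s$ and $n\ge2s$. Replace $u$ by $u(1+p^{n-s}t)$ in \eqref{eqn:ball}, where $t\in\Z_p$.
On the left, the ball is multiplied by $1+p^{n+E-s}t$.
On the right, each $R_e(u)/p^n$ is changed by $t/p^s$ modulo $\Z_p$. Hence the function
$$\sum_{e=0}^E\left[\frac{R_e(u)}{p^n}\right]_{\xi_e^{[s]}}:\ \Z/p^s\Z\longrightarrow\F$$
is a pattern of $\nu$ of depth $s$.

The polynomials $R_0,\dots,R_E$ have distinct degrees, so they satisfy Condition (M\"ob).
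Apply Theorem \ref{thm:main} to the symbols $\xi_e^{[s]}$ and the open set $U_s$, with $n$ a large multiple of $|\F^\times|$.
It lets the term $e=e_0$ run through a coset of $P(\xi_{e_0}^{[s]})$ while all the other terms stay fixed. By Lemma \ref{lem:growth},
$$\log\mathcal N_s(\nu)\ \ge\ p^{s-s_0}\log p\qquad(s\ge s_0).$$
By Lemma \ref{lem:christol}, $\nu\notin\mathcal A$.
\end{proof}

\section{Examples}\label{sec:examples}
\subsection{Powers of one numerator}
Let $[\,\cdot\,]^+$ be the plus modular symbol of the elliptic curve $X_0(11)$, scaled so that its values generate $\Z$.
The mod $\ell$ representation of this curve is surjective for every $\ell\ne5$.
By the proof of Corollary \ref{cor:newforms}, the reduction of this symbol modulo an integer $m$ prime to $5$ has period group $\Z/m\Z$.
Hence, for every prime $p$, every $r$ and all large $n$, the vector
$$\left(\left[\frac{u}{p^n}\right]^+,\left[\frac{u^2}{p^n}\right]^+,\dots,\left[\frac{u^r}{p^n}\right]^+\right),\qquad u\in(\Z/p^n\Z)^\times,$$
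takes every value in $(\Z/m\Z)^r$. This remains true if $u$ is confined to one unit class modulo a fixed power of $p$.

\subsection{A $3$-adic $L$-function}
The same curve has $a_3=-1$, so it is ordinary at $3$. Here the trivial branch is $2Z_f^+$.
By Theorem \ref{thm:L}, the reduction of its $3$-adic $L$-function is transcendental over $\F_3(T)$. This holds for every choice of topological generator, and after multiplication by any $(1+T)^c$ with $c\in\Z_3$.

\subsection{Two elliptic curves with $p=7$}
Let $E_1$ and $E_2$ be the curves 3364.c1 and 10800.dl1, for which the main conjecture at $7$ is verified in \cite{KKS}.
As recorded there, both are ordinary at $7$ with surjective mod $7$ representation.
These representations are not isomorphic, since $E_1$ has additive reduction at $29$ and $E_2$ has good reduction there.
By Theorem \ref{thm:L}, every non-zero additive polynomial over $\F_7(T)$ in the four series $\overline Z{}^\pm_{E_1}$, $\overline Z{}^\pm_{E_2}$ is transcendental over $\F_7(T)$.

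\end{document}
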